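\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\rit}{{\mathbb{R}}}
\newcommand{\cit}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Relaxed solutions for incompressible inviscid flows: failure of concentration-cancellation for the initial value problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\markboth{}{}

\section*{Abstract}
Consider a planar incompressible fluid whose initial velocity has finite energy and whose initial vorticity is a finite measure. DiPerna and Majda asked whether the approximations obtained by smoothing the datum, or by adding a small viscosity, converge to weak solutions of the Euler equations. Since the work of Delort, this is known when the vorticity has a sign. We show that the answer is negative in general. For a suitable fixed datum, both approximations converge along subsequences to a field which, after an arbitrarily short time, is as close as we wish to any prescribed time-dependent divergence-free field. We also prove that the limits of smooth solutions with bounded energy and bounded vorticity mass are just the subsolutions obeying such bounds. In particular, the ``multi-stream'' Euler equations, which relax the minimizing geodesic problem, do not relax the initial value problem.

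\section*{Introduction}
The Euler equations of an incompressible homogeneous fluid,
\begin{equation}\label{Euler}
\partial_t u+\nabla\cdot(u\otimes u)+\nabla p=0,\qquad \nabla\cdot u=0,
\end{equation}
have a ``relaxed'', ``multi-stream'' version, found by Brenier \cite{YB} in his study of minimizing geodesics on the group of volume-preserving diffeomorphisms. Its kinetic form is
\begin{equation}\label{kinetic}
\partial_t f+\nabla_x\cdot(\xi f)-\nabla_\xi\cdot(f\,\nabla p)=0,\qquad \int_\xi f(t,x,\xi)=1 .
\end{equation}
Brenier and Moyano \cite{BM} ask whether these equations are also the right relaxation of the initial value problem (IVP). They point out that the first two moments of $f$ form a \emph{subsolution} in the sense of De Lellis and Sz\'ekelyhidi \cite{DS}:
\begin{equation}\label{sub}
\partial_t V+\nabla\cdot M+\nabla p=0,\qquad \nabla\cdot V=0,\qquad M\ge V\otimes V .
\end{equation}

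A relaxation of the IVP should at least be satisfied by the limits of the usual approximations. We examine this requirement in a very favourable situation. The domain is $\rit^2$, the time interval $[0,T]$ is arbitrary, and $u_0$ is a \emph{vortex sheet datum}: a divergence-free field in $L^2(\rit^2)$ whose curl is a finite measure. Fix a nonnegative mollifier $\rho\in C^\infty_c$ of unit mass. Let $u^\ell$ be the solution of (\ref{Euler}) with datum $\rho_\ell*u_0$, and let $u_\nu$ be the Leray solution of the Navier-Stokes equations with viscosity $\nu$ and datum $u_0$. Both satisfy
\begin{equation}\label{bounds}
\|u(t)\|_{2}\le\|u_0\|_2,\qquad \|\curl u(t)\|_{1}\le\|\curl u_0\|_1 .
\end{equation}
They are therefore relatively compact in $C([0,T];L^p_{loc})$ for $p<2$. Thus there are no oscillations, and a limit $u^*$ has a single stream, $f=\delta(\xi-u^*)$. If this $f$ solves (\ref{kinetic}), then $u^*$ is a weak solution of (\ref{Euler}).

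Whether $u^*$ is a weak solution is the problem raised by DiPerna and Majda \cite{DM1,DM2}; see also \cite[Chapters 10 and 11]{MB}. Energy may concentrate in the limit, and the question is whether the concentrations always cancel in the equation. They do for steady flows \cite{DM2}. They also do when the singular part of $\curl u_0$ has a sign, by Delort's theorem \cite{De} and its extensions \cite{Ma,EM,Sc}, and for certain mirror-symmetric data \cite{LLX}. To our knowledge, the general case has remained open.

Several flexibility results are known in neighbouring settings. Sz\'ekelyhidi and Wiedemann \cite{SW} generate every measure-valued solution by \emph{weak} solutions, with no control of the vorticity. Cheverry and Gu\`es \cite{CG} defeat cancellation with oscillating approximate solutions, which do not obey (\ref{bounds}). The closest work to ours is that of Bru\`e, Colombo and Kumar \cite{BCK}, who use fast vortex dipoles to build nonunique weak solutions with integrable vorticity; as they note, these are not vanishing viscosity solutions. Nonunique inviscid limits are obtained in \cite{ACM} with the help of an external force. In the opposite direction, the IVP is well behaved for generic data in $L^2$ \cite{Ga}. The recent preprint \cite{Li} concerns the existence of weak solutions for vorticities of arbitrary sign, which is a different question from the convergence of $u^\ell$ and $u_\nu$.

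We answer the question of DiPerna and Majda in the negative. Theorem \ref{main} states that, for \emph{every} divergence-free $V\in C([0,T];L^2)$ and every $\epsilon>0$, there is a vortex sheet datum for which subsequences of $u^\ell$ and of $u_\nu$ have a common limit $u^*$ with
$$
\|u^*(t)-V(t)\|_2\le\epsilon,\qquad \epsilon\le t\le T .
$$
So neither (\ref{Euler}) nor (\ref{kinetic}) survives in the limit. What does survive is (\ref{sub}), and nothing more: Theorem \ref{approx} and Corollary \ref{closure} show that subsolutions with measure vorticity are limits of exact, smooth, unforced solutions with bounded energy and bounded vorticity mass. Our proof uses the whole plane. The datum of Theorem \ref{main} is not compactly supported, and we do not claim that its vorticity is carried by a curve.

Let us describe the method. In Section \ref{s1}, a simplified stage of the scheme of \cite{BCK} gives approximate solutions with an error stress of size $1/\lambda$ and derivatives bounded by powers of $\lambda$. The difficulty is to remove this error, which the dynamics may amplify exponentially in a power of $\lambda$. We can act only on the initial datum, so we make the fluid control itself. In Section \ref{s2}, the vorticity is replaced by point vortices and the error by weak repulsive forces between them. In Section \ref{s3}, all these forces are supplied by one tiny dipole, which shuttles freely between the vortices. In Section \ref{s4}, much weaker dipoles arriving from far away stabilize the motion. Brouwer's theorem selects their initial strengths so that they act as a feedback. Sections \ref{s5} and \ref{s6} contain the two theorems.

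\section{Approximate solutions with bounded vorticity mass}\label{s1}
We identify $\rit^2$ with $\cit$, so that $x^\perp=ix$. We write $\PP$ for the Leray projector and $v\odot w=\frac12(v\otimes w+w\otimes v)$. Matrices carry the Euclidean norm, $\|\cdot\|_1$ also denotes total variation, and
$$
\|\mu\|_*=\sup\Big\{\int\varphi\,d\mu,\;\;|\varphi|\le1,\;|\nabla\varphi|\le1\Big\}.
$$
Convergence in $C_wL^2$ is weak $L^2$ convergence, uniformly on $[0,T]$. A \emph{smooth solution} is a finite-energy solution of (\ref{Euler}) with vorticity in $C^\infty_c([0,T]\times\rit^2)$. We use freely the global existence, uniqueness and continuous dependence of solutions with bounded integrable vorticity \cite[Chapter 8]{MB}.

Most objects depend on a large integer $\lambda$. Constants $C$ do not depend on $\lambda$, and $o(1)$ refers to $\lambda\to\infty$. A quantity is \emph{moderate} if it is bounded by some power of $\lambda$, and \emph{negligible} if it is eventually smaller than every negative power, uniformly in time. We fix the negligible number
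$$
\delta=\exp(-\log^2\lambda).
$$
In Sections \ref{s2} to \ref{s4}, we first bound the data by a power $\Lambda\ge\lambda$ of $\lambda$, and then take the new parameters to be large positive or negative powers of $\Lambda$. There, $Y=O(X)$ and $X\gtrsim Y$ mean $|Y|\le\Lambda^CX$, where $C$ \emph{does not depend on the exponents of the new parameters}.

We consider the Euler-Reynolds system
\begin{equation}\label{ER}
\partial_tV+\nabla\cdot(V\otimes V+R)+\nabla p=0,\qquad\nabla\cdot V=0,
\end{equation}
where $R$ is symmetric, with no sign condition. A solution is \emph{of type $(E,m)$} if $V\in C([0,T];L^2)$, $R\in C([0,T];L^1)$, $\curl V(0)$ has compact support and, for all $t$,
\begin{equation}\label{type}
\|V(t)\|_2^2+C_0\|R(t)\|_1\le E,\qquad \|\curl V(t)\|_1+C_0\|R(t)\|_1^{1/2}\le m .
\end{equation}
The absolute constant $C_0$ is fixed in the next proof. We need two elementary tools.

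\emph{Energy reservoirs.} Let $\mathcal L\phi=\nabla\nabla^\perp\phi+(\nabla\nabla^\perp\phi)^T$, so that $\nabla\cdot\mathcal L\phi=\nabla^\perp\Delta\phi$. There are radial $\phi\in C_c^\infty$ for which $B=\nabla^\perp\Delta\phi$ has $\|B\|_2=1$ and $\|\curl B\|_1$ as small as we wish. Indeed, take for $\Delta\phi$ a smoothed and normalized version of $\min(L,(-\log|x|)_+)$, with $L$ large and with its mean removed by a fixed radial bump. The fields $B^r=r^{-1}B(\cdot/r)$ are steady solutions with the same two norms. Moreover $\|B^r\|_p\le Cr^{2/p-1}$, and $B^r$ is the divergence of a compactly supported symmetric tensor of $L^1$ norm $Cr^2$.

\emph{Cutting off a stress.} Let $v,w\in L^2$ be divergence-free, with vorticities in $\{|x|\le L\}$. Outside this disc, $\bar v\bar w$ is holomorphic and decays like $|x|^{-4}$. Hence $\bar v\bar w=G''$, with $G$ holomorphic and decaying like $|x|^{-2}$. Let $\chi_L$ be a rescaled cutoff, equal to $0$ for $|x|\le2L$ and to $1$ for $|x|\ge3L$. The tensor
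$$
N_L(v,w)=\tfrac12\nabla^2(\chi_L\re G)+\tfrac12\chi_L\,(v\cdot w)I
$$
equals $v\odot w$ for $|x|\ge3L$, and its divergence is a gradient. By the maximum principle,
\begin{equation}\label{null}
\|N_L(v,w)\|_1\le CL^2\sup_{|x|=2L}|v||w| .
\end{equation}

\begin{Proposition}\label{P1}
Let $(V,R)$ be of type $(E,m)$ and let $\epsilon>0$. For large $\lambda$, there are $C^\infty$ solutions $(u,S)$ of (\ref{ER}), all of whose derivatives are moderate, such that $S\ge0$, both $S$ and $\curl u$ are supported in a fixed disc and, for all $t$,
$$
\|S\|_1+\big|\|u\|_2^2-E-\epsilon\big|\le \frac C\lambda,\qquad\|\curl u\|_1\le m+\epsilon,\qquad\|\curl(u-V)\|_*\le\epsilon .
$$
\end{Proposition}

\subsection*{Proof of Proposition \ref{P1}}
\subsubsection*{Step 1}
Mollify $V$ and $M=V\otimes V+R$ in space, obtaining $\tilde V$ and $\tilde M$. Approximate $\tilde M$ in $C([0,T];W^{2,1}\cap H^1)$ by a symmetric $M'\in C^\infty_c([0,T]\times\rit^2)$, and set
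$$
v=\tilde V(0)-\PP\nabla\cdot\int_0^tM',\qquad R'=M'-v\otimes v+N_L(v,v),
$$
with $L$ large. Then $(v,R')$ is a $C^\infty$ solution of (\ref{ER}), and $\curl v$ and $R'$ have compact support. The bounds (\ref{type}) hold up to arbitrarily small errors, and $\|\curl(v-V)\|_*$ is arbitrarily small.

Multiples of $I$ can be added to $R'$. Let $(R_1,R_2)$ be the first row of its traceless part, let $\chi_0$ be a cutoff equal to $1$ on its support, and put
$$
c_0,c_2=\chi_0\sqrt{R_1^2+\epsilon_1^2}\pm R_1,\qquad c_1,c_3=\chi_0\sqrt{R_2^2+\epsilon_1^2}\pm R_2,\qquad e_k=\exp(ik\pi/4).
$$
We may then replace $R'$ by $\sum c_k\,e_k\otimes e_k$. Here $c_k\ge0$ and, for small $\epsilon_1$, $\sum\int c_k(t)\le2\|R(t)\|_1$ up to an arbitrarily small error. None of this depends on $\lambda$.

\subsubsection*{Step 2}
The Lamb-Chaplygin dipole (see \cite[Section 2]{BCK}) is a solution $W^e(x-te)$ of (\ref{Euler}), $|e|=1$. Its vorticity is Lipschitz, is supported in the unit disc, and is a radial function times $x\cdot ie$. Thus $W^e=\PP(\mu e)$, with $\mu$ radial, supported in the unit disc, and $\int\mu=2\pi$. We mollify $\mu$ radially at scale $1/\lambda$ and keep the same notation. This creates an error stress bounded by $C/\lambda$. By the mean value property, its traceless part vanishes for $|x|\ge2$. We write $\mu_r=r^{-2}\mu(\cdot/r)$.

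Let $K$ be large, $N=\lambda^K$, $r=\lambda^{-2K}$, $r'=\lambda^{-2}$ and $\tau=r/\lambda$. Divide time into blocks, each made of $N$ slots of length $\tau$. For the block starting at $t_0$, let $A^2=\sum\int c_k(t_0)$. By rounding masses on a grid of mesh $N^{-1/4}$, we find $N$ points $x_n$ in a fixed disc and indices $k(n)$ such that
\begin{equation}\label{round}
\Big\|\frac{A^2}N\sum_{k(n)=k}\delta_{x_n}-c_k(t_0)\Big\|_*\le CN^{-1/4}.
\end{equation}
Fix $0\le\chi\in C_c^\infty(0,1)$ with $2\pi\int\chi^2=1$. On the $n$-th slot $[t_n,t_n+\tau]$, set $e=e_{k(n)}$ and
$$
a(t)=A\chi\Big(\frac{t-t_n}\tau\Big),\quad X(t)=x_n+\frac er\int_{t_n}^ta,\quad w=\frac arW^e\Big(\frac{x-X}r\Big).
$$
We fix $C_0$ so that $\|w\|_2^2\le C_0A^2/2$ and $\|\curl w\|_1\le C_0A/\sqrt2$.

Up to the mollification error, $w$ solves the Euler equations with the force $\dot a\,r\mu_r(x-X)e$. Now $\mu_r-\mu_{r'}=\Delta\varphi$, with $\varphi$ radial, compactly supported and $\|\nabla\varphi\|_1\le Cr'$. Also
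$$
e\Delta\varphi=\nabla\cdot(2e\odot\nabla\varphi)-\nabla(e\cdot\nabla\varphi),\qquad |\dot a|r\le C\lambda .
$$
So we may replace the force by $F=\dot a\,r\mu_{r'}(x-X)e$, at the price of a stress of $L^1$ norm $C/\lambda$. Integrating by parts on a slot,
$$
\int F\,dt=\nabla\cdot\int a^2\mu_{r'}(x-X)\,e\otimes e\,dt=\tau A^2\,\nabla\cdot\big(\Theta_{k(n)}(x-x_n)\,e\otimes e\big).
$$
The kernels $\Theta_k$ depend only on $k$ and on the block. They have integral one, bounded $L^1$ norm and support in $\{|x|\le C/\lambda\}$. Their $C^3$ norms are bounded by a power of $\lambda$ independent of $K$. By (\ref{round}), the average of $F$ over the block is $\nabla\cdot R'(t_0)$, up to $C/\lambda$ in $C^1$. Blocks have length at most $\lambda^{-K}$, and therefore
$$
q=\int_0^t(\nabla\cdot R'-F)\qquad\text{satisfies}\qquad\|q(t)\|_{C^1}\le C/\lambda .
$$
Its support lies in a fixed disc.

\subsubsection*{Final step}
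Choose a reservoir $B$ with small vorticity mass and a point $x_*$ away from all the paths $X$. Set
$$
u=v+w+\PP q+b,\qquad b=\alpha(t)B^r(x-x_*),\qquad\alpha^2=E+\epsilon-\|v\|_2^2-\|w\|_2^2 .
$$
By (\ref{type}), we have $\alpha^2\ge\epsilon/2$, so $|\dot\alpha|\le C/\tau$. Thus $\partial_tb$ is the divergence of a stress of norm at most $C\lambda r$. All products of two different terms of $u$ have $L^1$ norm at most $C/\lambda$. This is because $\|w\|_{3/2}+\|b\|_{3/2}\le Cr^{1/3}$, $\|\PP q\|_2\le C/\lambda$, and $w$ is bounded near $x_*$. By (\ref{null}), these products can be cut off at a fixed radius with the same bound.

We get a compactly supported $S$ with $\|S\|_1\le C/\lambda$, and the energy estimate. Adding $(|S|^2+\lambda^{-2})^{1/2}I$ times a cutoff makes $S\ge0$. The bounds on $\curl u$ follow from (\ref{type}) and from $\|\curl w\|_*+\|\curl b\|_*\le Cr$. \qed

\section{Point vortices with repulsive pair forces}\label{s2}
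For $n$ point vortices $z_j$ with circulations $2\pi\kappa_j$, we call $\kappa_j$ the strengths and set
$$
b_j(z)=\sum_{k\ne j}\frac{i\kappa_k}{\ov{z_j-z_k}},\qquad\sigma_j(z)=\sum_{k\ne j}\frac{\kappa_k}{(z_j-z_k)^2},
$$
$$
H(z)=-2\pi\sum_{j\ne k}\kappa_j\kappa_k\log|z_j-z_k| .
$$
The point vortex system is $\dot z=b(z)$. It conserves $H$, and $\sigma_j$ measures the strain at $z_j$. A configuration is \emph{moderate} if $n$, $|\kappa_j|^{\pm1}$, $|z_j|$ and $|z_j-z_k|^{-1}$ are moderate.

We now sample the vorticity at random. We also represent the stress by central pair forces, as is done in peridynamics \cite{Si}.

\begin{Proposition}\label{P2}
Let $(u,S)$ be given by Proposition \ref{P1}. There are moderate configurations $y(t)$ in a fixed disc, with constant strengths and moderate $\dot y,\ddot y$, and numbers $\Pi_{jk}(t)=\Pi_{kj}(t)\ge0$, such that
$$
\sum\kappa_j=0,\qquad|\kappa_j|\le\frac1\lambda,\qquad2\pi\sum|\kappa_j|\le m+2\epsilon,\qquad|\sigma_j(y)|\ge1,
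$$
$$
\Big\|2\pi\sum\kappa_j\delta_{y_j}-\curl u\Big\|_*+|H(y)-E-\epsilon|+\sum\Pi_{jk}\le\frac C\lambda,
$$
\begin{equation}\label{truss}
\sum_j\Big|\kappa_j(\dot y_j-b_j(y))-\sum_{k\neq j}\frac{i\,\Pi_{jk}}{\ov{y_j-y_k}}\Big|\le\lambda^{-6}.
\end{equation}
\end{Proposition}

\subsection*{Proof of Proposition \ref{P2}}
\subsubsection*{Step 1}
With $\omega=\curl u$ and $f=-\nabla\cdot S-\frac12\nabla\operatorname{tr}S$, we have
$$
\partial_t\omega+\nabla\cdot(u\omega+if)=0 .
$$
Take a fixed disc $D$ and a cutoff $\chi\in C_c^\infty(D)$ equal to $1$ on the supports of $\omega$ and $S$. On $D$, set
$$
\varrho=\chi\sqrt{\omega^2+\lambda^{-2}}+\gamma(t)\chi+\lambda^{-1},\qquad\varrho^\pm=(\varrho\pm\omega)/2\ge1/(2\lambda),
$$
where $\gamma(t)\ge0$ is chosen so that each $\varrho^\pm$ has mass $m_0=m/2+\epsilon$. Bogovski\u\i's operator gives $J$, compactly supported in $D$ and with moderate derivatives, such that $\partial_t\varrho+\nabla\cdot J=0$. Then $\varrho^\pm$ solve the continuity equation with the velocities
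$$
c^\pm=\frac{J\pm(u\omega+if)}{2\varrho^\pm}.
$$
Define $f^\pm$ by $if^\pm=\pm\varrho^\pm(c^\pm-u)$. Then $f^++f^-=f$. Let $F=(f^+-f^-)/2$.

Fix a radial $0\le\phi\in C_c^\infty$ with $\int\phi\,\zeta_1^2\zeta_2^2\,d\zeta=1$, and let $C_1=2/\int\phi\,\zeta_1^2$. For $x,x'\in D$ and $\zeta=(x-x')/\ell$, put
$$
k(x,x')=\phi(\zeta)\Big(\frac1{2\ell^4}\,S\big(\tfrac{x+x'}2\big):\zeta\otimes\zeta+\frac{C_1}{\ell^3}\,(F(x)\cdot\zeta)_+\Big)\ge0 .
$$
By Taylor's formula, with errors measured in $L^1(D)$,
\begin{equation}\label{pair}
\int_Dk\,(x-x')\,dx'=f^+(x)+O(\ell),\qquad\int_Dk\,(x'-x)\,dx=f^-(x')+O(\ell).
\end{equation}
Indeed, the first part of $k$ contributes $f/2$ to both integrals, the second contributes $\pm F$, and the boundary layer has area $O(\ell)$. Also
$$
\iint k\,|x-x'|^2\le C\|S\|_1+O(\ell).
$$
We fix $\ell$, a negative power of $\lambda$, so that these errors are below $\lambda^{-7}$, and enlarge $\Lambda$ to bound $1/\ell$.

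\subsubsection*{Step 2}
Let $N$ be a large power of $\Lambda$. For each sign, take $N$ independent trajectories of $c^\pm$ with initial law $\varrho^\pm(0)/m_0$, and give them the strength $\pm\kappa$, where $\kappa=m_0/(2\pi N)$. Their speeds and the densities of their laws are $O(1)$. With $d_0=N^{-9/8}$, we have three estimates in expectation.

(i) The $\|\cdot\|_*$ distance between each empirical measure and $\varrho^\pm/m_0$ is $O(N^{-1/8})$, uniformly in time. At a fixed time, a grid of mesh $N^{-1/4}$ and the Cauchy-Schwarz inequality give $O(N^{-1/4})$. We then sum over a time grid of mesh $N^{-1/8}$.

(ii) The number of pairs that ever come within distance $d_0$ is $O(N^2d_0)=O(N^{7/8})$. To see this, use a time grid of mesh $d_0$.

(iii) The function $Y(t)=N^{-2}\sum_{j\ne k}(d_0+|y_j-y_k|)^{-9/8}$ has supremum $O(1)$. Indeed, by independence,
$$
\mathbb EY=O(1),\qquad\operatorname{Var}Y=O(N^{-1}+N^{-2}d_0^{-1/4})=O(N^{-1}),
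$$
$$
\mathbb E\dot Y^2=O(d_0^{-1/4}+N^{-2}d_0^{-9/4})=O(N),
$$
and we apply $\sup Z^2\le T^{-1}\int Z^2+2\int|Z\dot Z|$ to $Z=Y-\mathbb EY$.

Fix a sample satisfying the three estimates. Delete the vortices involved in (ii), and as many others as needed to restore $\sum\kappa_j=0$. Estimate (i) is unaffected. With $d_1=N^{-1/32}$, (iii) gives for the remaining vortices
$$
N^{-2}\sum_{0<|y_j-y_k|\le d_1}|y_j-y_k|^{-1}=O(d_1^{1/8}).
$$
The kernels $1/\bar x$ and $\log|x|$, truncated at scale $d_1$, have Lipschitz constants $O(N^{1/16})$. Hence, by (i),
$$
\sum_j|\kappa_j|\,|b_j(y)-u(y_j)|+\big|H(y)-\|u\|_2^2\big|=O(N^{-1/256}).
$$
For a positive vortex $j$ and a negative vortex $l$, set
$$
\Pi_{jl}=\Pi_{lj}=\frac{2\pi\kappa^2\,k(y_j,y_l)\,|y_j-y_l|^2}{\varrho^+(y_j)\,\varrho^-(y_l)},
$$
and set $\Pi=0$ for equal signs. By (i), the sums over vortices can be replaced by integrals, up to $O(N^{-1/8})$. Since $\kappa_j(\dot y_j-u(y_j))=i\kappa f^\pm(y_j)/\varrho^\pm(y_j)$, formula (\ref{pair}) yields (\ref{truss}) with room to spare. All the other claims follow, except the one on $\sigma_j$.

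\subsubsection*{Final step}
Enlarge $\Lambda$ to bound the configuration just obtained, and let $d$ be a large negative power of $\Lambda$. Replace each vortex by the two vortices
$$
y_j\pm d\exp\big(i\kappa_jt/(4d^2)\big),
$$
of strength $\kappa_j/2$. Their rotation is exactly the one they induce on each other. Share each $\Pi_{jk}$ equally among the four corresponding pairs. All the quantities above change by $O(d)$, except $H$, which also changes by at most $C\log\lambda\sum\kappa_j^2\le1/\lambda$. The strain at each vortex is now dominated by its partner, and is $\gtrsim d^{-2}$. \qed

\section{Realization of the pair forces by a single dipole}\label{s3}
We add a \emph{messenger}, made of two vortices at $Z\pm w/2$ with strengths $\pm g$, where $g=\lambda^{-1/4}$. Alone, it would move with velocity $P=-ig/\bar w$. The other vortices $z_1,\dots,z_n$ are called \emph{slow}, and $b_j,\sigma_j$ refer to them only.

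A fast body shuttling between slow ones is a classical device in celestial mechanics \cite{Xia}. Dorsz and Glass \cite{DG} control many point vortices by a single one, whose path is imposed from outside. Our messenger must move freely, and we steer it through the unstable equilibria of the three-vortex problem \cite{Ar}.

Assume that $|\kappa_j|\le1/\lambda$, and that $\Lambda$ bounds $n$, $|\kappa_j|^{-1}$, $|z_j|$, $|z_j-z_k|^{-1}$ and $|\sigma_j|^{-1}$. Let $h$ be a large negative power of $\Lambda$. The length $|w|$ will remain comparable to $h$. Near $z_j$, we use the variables
$$
\zeta=\xi+i\eta=\frac{z_j-Z}w,\qquad ds=\frac{g\,dt}{|w|^2},\qquad\theta=\frac{\kappa_j}g,\qquad q=\frac1{\zeta^2-1/4}.
$$
Notice that $|\theta|\le\lambda^{-3/4}$. The mutual velocities of the three vortices are
$$
\dot z_j=\frac{ig}{\bar w}\bar q,\qquad\dot Z=-\frac{ig}{\bar w}(1+\theta\bar\zeta\bar q),\qquad\dot w=-\frac{ig}{\bar w}\theta\bar q .
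$$
Adding the field of the other vortices, we get, as long as $|Z-z_j|\le h^{1/5}$ and with $'=d/ds$,
\begin{equation}\label{shape}
\zeta'=i\big(1+(1+2\theta\xi)\bar q\big)+\mathcal R,\qquad w'/w=-i\theta\bar q+O(h^2),\qquad\mathcal R=O(h).
\end{equation}
For bounded $\zeta$, expanding that field at $z_j$ gives more precisely
\begin{equation}\label{strain}
\mathcal R=i\eta\gamma+O(h^3),\qquad\gamma=2i\bar\sigma_j\bar w^2/g,\qquad|\gamma|\gtrsim h^2 .
\end{equation}
We introduce the function
$$
\Phi=\frac1\xi\Big(\frac{\log(1+2\theta\xi)}{2\theta}+\log\Big|\frac{\zeta-1/2}{\zeta+1/2}\Big|\Big).
$$
It is smooth for bounded $\zeta\ne\pm1/2$, including at $\xi=0$ and $\theta=0$, and $\partial_\eta\Phi=2\eta|q|^2$. When $\mathcal R=0$, the product $\xi\Phi$ is a first integral. With $\alpha=2\eta|q|^2(1+2\theta\xi)$, we find
\begin{equation}\label{normal}
\begin{aligned}
\xi'&=-\alpha\xi+O(h^2),\\
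\Phi'&=\alpha\Phi+2\eta^2|q|^2\re\gamma-\eta\,\partial_\xi\Phi\,\im\gamma+O(h^3).
\end{aligned}
\end{equation}
There are two saddles $\zeta_\pm=\pm i\sqrt3/2$, where $q=-1$, $\Phi=0$ and $\alpha=\pm\sqrt3$. For $\theta=0$, the set $\{\Phi=0\}$ is the oval $\xi^2+\eta^2+1/4=\xi\coth\xi$. Each of its halves is an orbit of the unperturbed equation going from $\zeta_-$ to $\zeta_+$.

Near $\zeta_\pm$ we use $(\xi,\Phi)$ as coordinates. We denote by $Q_\pm$ the boxes $|\xi|,|\Phi|\le r$, where $r$ is a small absolute constant. Orbits can leave $Q_-$ only through $\xi=\pm r$, and $Q_+$ only through $\Phi=\pm r$, and they do so transversally. So Wa\.zewski's argument applies. If a connected family of orbits starting in a box has members leaving through both exit sides before a given time, then one member stays in the box up to that time.

Let $\eta_1=\sqrt3/2+r/4$. Since $|q|\le(\eta^2+1/4)^{-1}$ for $|\eta|\ge1/2$, we have
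\begin{equation}\label{through}
\eta'\ge1/C\quad\text{and}\quad|\xi'|\le C\qquad\text{when }|\eta|\ge\eta_1 .
\end{equation}

We say that the messenger is \emph{parked at $j$} if the exact solution starting from the present state has $\zeta\in Q_-$ for $0\le s\le20/|\theta|$. For given $z$ and $w$, there is such a state on the segment $\{\eta=-\eta_1,\,|\xi|\le r\}$, which crosses $Q_-$. For a parked state we set $\hat z_j=z_j+gw/\kappa_j$, and $\hat z_l=z_l$ for $l\ne j$.

\begin{Lemma}\label{flight}
Let the messenger be parked at $j$, with $h/2\le|w|\le2h$, and let $k\ne j$. There is a solution of the point vortex system, interrupted by $O(1)$ negligible jumps of $Z$, which ends with the messenger parked at $k$. Its duration satisfies $\Delta t\gtrsim h$ and $\Delta t=O(h)$. All mutual distances stay $\gtrsim h$, the slow vortices move by $O(h)$ and, for all $l$,
\begin{equation}\label{transfer}
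\kappa_l\,\Delta\hat z_l=\Delta t\,\Big(\kappa_lb_l(z)+\frac{ig^2(\delta_{lk}-\delta_{lj})}{\ov{z_k-z_j}}+O(h^{1/16})\Big).
\end{equation}
\end{Lemma}

\subsection*{Proof of Lemma \ref{flight}}
Until the final step, we assume that no other slow vortex lies within $h^{1/8}$ of the segment $[z_j,z_k]$.

\subsubsection*{Step 1}
Consider an exact orbit that stays in one of the boxes for $0\le s\le20/|\theta|$. By (\ref{shape}), $|w|$ stays comparable to $h$. Moreover, $\arg w$ turns by more than $8$ while $s$ runs through
$$
I=[1/|\theta|,10/|\theta|].
$$
The slow vortices move by $O(h)$.

At some time in $I$, increase the unstable coordinate $X$ by $\delta$, moving only $Z$. (Thus $X=\xi$ in $Q_-$ and $X=\Phi$ in $Q_+$.) We claim that the new orbit leaves through $X=r$ within a time $\log^2\lambda$.

Indeed, use the variables $(\xi,\Phi,\log w,z_1,\dots,z_n)$ with the maximum norm. The system is then the linear saddle in $(\xi,\Phi)$, plus a field with Lipschitz constant at most $1/10$. So the difference $\Delta X$ between the two orbits keeps dominating all other differences, and $\Delta X'\ge\Delta X$. As the first orbit stays in the box, the claim follows. The exit state depends continuously on the time of the jump. By (\ref{normal}), its stable coordinate is $o(1)$.

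\subsubsection*{Step 2}
Apply this to the parked orbit, with a jump at $s_1\in I$. After leaving $Q_-$, the orbit follows the oval. After a further time, which is an absolute constant, it is in the interior of $Q_+$.

Since $w$ turns while $\sigma_j$ hardly changes, we can choose $s_1$ so that $\gamma(s_1)=\gamma_1$ is real and positive. Then $\gamma=\gamma_1(1+o(1))$ as long as $|s-s_1|\le3\log^2\lambda$. We now use (\ref{normal}) three times.

In $Q_-$, we have $\Phi'\ge\alpha\Phi+\gamma_1$ with $-2\le\alpha\le-1$. Integrating from $s_1-\log^2\lambda$ gives $\Phi\ge\gamma_1/3$ at the exit. Along the oval, $\Phi'\ge\alpha\Phi-o(\gamma_1)$, so $\Phi\ge\gamma_1/C$ on arrival in $Q_+$. There, $\Phi'\ge\Phi$, and the orbit leaves through $\Phi=r$ within a time $C\log\lambda$.

If instead we choose $s_1$ so that $\gamma(s_1)$ is real and negative, the orbit leaves through $\Phi=-r$. Hence, for some $s_1\in I$, it stays in $Q_+$ for a time $20/|\theta|$. We fix this value and restart the clock on arrival in $Q_+$.

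\subsubsection*{Step 3}
Apply Step 1 in $Q_+$, with a jump at $s_2\in I$. The orbit leaves with $\eta>\eta_1$. By (\ref{through}), it reaches $\eta=h^{-1/2}$ at a physical time $t_a$, with $|Z-z_j|=O(h^{1/2})$. Between the jump and $t_a$, $\log w$ changes by $o(1)$.

Let $w_a=w(t_a)$. The direction of flight $e_a=-iw_a/|w_a|$ depends continuously on $s_2$ and makes more than a full turn. Let $e$ be the direction of $z_k-z_j$. We restrict $s_2$ to an interval on which the angle from $e$ to $e_a$ stays in $[-h^{1/4},h^{1/4}]$, and takes the two extreme values at the endpoints.

From now on, $\zeta$ is the variable attached to $z_k$. Let $t_b$ be the first time at which $\eta=-h^{-1/2}$. Consider the part of $[t_a,t_b]$ on which $|w/w_a-1|\le h^{1/3}$. There the messenger advances along $e$ with speed $\gtrsim1/h$ and stays within $O(h^{1/4})$ of the segment. It keeps a distance $\gtrsim h^{1/2}$ from all slow vortices, whose speeds are $O(1)$. Therefore
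\begin{equation}\label{free}
\int|Z-z_l|^{-2}dt=O(h^{1/2})\qquad\text{for all }l .
\end{equation}
Since $|\dot w/w|=O(\sum|Z-z_l|^{-2})$, a continuity argument gives, on all of $[t_a,t_b]$,
$$
w=w_a(1+O(h^{1/2})),\qquad\dot Z=\frac{g}{|w_a|}\,e_a\,(1+O(h^{1/2})).
$$
At $t_b$, we thus have $|Z-z_k|=O(h^{1/4})$ and
$$
|w|\,\xi=\im\big((z_k-z_j)\bar e_a\big)+O(h^{1/2}).
$$
At the two endpoints of our interval, $\xi$ has opposite signs and $|\xi|\gtrsim h^{-3/4}$. By (\ref{through}), the orbit goes on to $\eta=-\eta_1$, while $\xi$ changes by at most $Ch^{-1/2}$. All these crossings are transversal, so the final state is continuous in $s_2$. On a subinterval, it sweeps the segment $\{\eta=-\eta_1,\,|\xi|\le r\}$. So, for some $s_2$, it is parked at $k$.

\subsubsection*{Step 4}
The phases before $t_a$ and after $t_b$ last $O(h^{3/2})$. During the first, the internal interactions of the triple cancel in the derivative of $\kappa_jz_j+gw$, which is therefore $O(1)$. The same holds for $\kappa_kz_k+gw$ during the last. In between, (\ref{free}) shows that the field of the messenger displaces each slow vortex by $O(h^{3/2})$. Since $w_a=i|w_a|e+O(h^{5/4})$, we obtain
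\begin{equation}\label{one}
\begin{aligned}
\kappa_l\Delta\hat z_l&=\kappa_lb_l\Delta t+ig|w_a|e\,(\delta_{lk}-\delta_{lj})+O(h^{5/4}),\\
\Delta t&=|w_a||z_k-z_j|/g+O(h^{5/4}).
\end{aligned}
\end{equation}
This implies (\ref{transfer}).

\subsubsection*{Final step}
In general, choose a chain of slow vortices from $j$ to $k$, with consecutive vertices distinct, that minimizes the sum of $(\text{length}-6h^{1/8})$ over its edges. It has $O(1)$ edges. No other vortex is within $2h^{1/8}$ of an edge, since inserting it would lower the sum. The total length is $|z_k-z_j|+O(h^{1/8})$, so every edge has direction $e+O(h^{1/16})$.

We follow the edges in turn. Up to the negligible effect of the jumps, the full Hamiltonian
\begin{equation}\label{ham}
H(z)+4\pi g^2\log|w|-4\pi g\sum_l\kappa_l\log\Big|\frac{z_l-Z-w/2}{z_l-Z+w/2}\Big|
\end{equation}
is conserved, while $H(z)$ changes by $O(h)$. The last term is at most $C/\lambda$ at parked states, so $|w|$ is the same at all of them, up to a factor $1+o(1)$. The last term is $O(h^{1/2})$ at the times $t_a$, so $|w_a|$ is the same for all edges, up to a factor $1+O(h^{1/2})$. Summing (\ref{one}) along the chain gives the same formulas with errors $O(h^{17/16})$. \qed

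\medskip
We call \emph{almost exact motion} a Lipschitz path of moderate configurations on $[0,T]$ for which $\dot z-b(z)$ is negligible.

\begin{Proposition}\label{P3}
Let $y$ be given by Proposition \ref{P2}. There is an almost exact motion with $H=E+\epsilon+o(1)$, made of vortices of strengths $\kappa_j$ that stay within $1/\lambda$ of $y_j(t)$, and of six more vortices. The six new strengths have sum zero and absolute values at most $\lambda^{-1/4}$.
\end{Proposition}

\subsection*{Proof of Proposition \ref{P3}}
Let $L=\lambda^4$. Besides the messenger, we add four slow vortices, the \emph{anchors}, at the points $i^aL$, with strengths $(-1)^aL^{-1/2}$, $a=0,\dots,3$.

Suppose that the anchors are within distance $1$ of these points, and that the original vortices are within $1/\Lambda$ of $y(t)$, where $\Lambda$ is a large enough power of $\lambda$. At an original vortex, the anchors induce a velocity at most $C\lambda^{-6}$, and $|\sigma_j|\ge1/2$. At an anchor, the other anchors induce a strain of modulus $(1/4+o(1))L^{-5/2}$. The original vortices, being neutral, contribute at most $CL^{-3}$ to it. So the standing assumptions of this section hold. Moreover, $|H(z)-E-\epsilon|\le C/\lambda$.

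Let $h$ be a large negative power of $\Lambda$, and $\tau=h^{1/16}$. We start from $y(0)$, with the messenger parked and $|w|=h$. As long as the above conditions hold, (\ref{ham}) gives $|w|=h(1+o(1))$ at every parked state. So Lemma \ref{flight} can be iterated.

Assume that, at some time $t\le T$, the messenger is parked and
\begin{equation}\label{track}
|\hat z_j-y_j(t)|\le\tau^{3/2}\qquad\text{for all original vortices.}
\end{equation}
By (\ref{truss}), we can write, for these vortices,
\begin{equation}\label{wanted}
\kappa_j\Big(\frac{y_j(t)+\tau\dot y_j(t)-\hat z_j}\tau-b_j(z)\Big)=\sum_k\frac{i\,\Pi_{jk}(t)}{\ov{z_j-z_k}}+r_j,
\end{equation}
with $\sum|r_j|\le C\lambda^{-6}$. As $a$ runs through the anchors, the vectors $iL/\ov{(z_j-z_a)}$ are close to $\pm1$ and $\pm i$. We can therefore absorb $r_j$ in the sum, by means of coefficients $0\le\Pi_{ja}\le CL|r_j|$. The sum of all coefficients is still at most $C/\lambda<g^2$. We give one pair of anchors the coefficient that makes $\sum_{j<k}\Pi_{jk}=g^2$.

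For each pair $j<k$ in turn, we send the messenger to $j$ and let it shuttle between $j$ and $k$ for a time $\tau\Pi_{jk}/g^2+O(h)$. The whole round lasts $\tau+O(h)$, and the slow vortices move by $O(\tau)$. The right-hand side of (\ref{transfer}) is symmetric in $j$ and $k$. Comparing it with (\ref{wanted}), we see that $\hat z_j$ ends at $y_j(t)+\tau\dot y_j(t)+O(\tau^2)$. So (\ref{track}) holds again. During the round, an anchor moves by at most
$$
C\tau(L^{-1}+g^2L^{-1/2})+O(\tau^2)=o(\tau).
$$
We can thus continue up to time $T$.

Let now $z$ denote the path of all the vortices, messenger included. It has a moderate number of negligible jumps. Hence $z(0)+\int_0^tb(z)$ differs from it by a negligible amount and is an almost exact motion. The value of $H$ follows from (\ref{ham}), since $g^2\log h=o(1)$. \qed

\section{From point vortices to smooth solutions}\label{s4}
We replace the points by discs of radius $\delta$. The classical localization estimates \cite{MP} lose an exponential factor, which we cannot afford. The next lemma has only polynomial losses. Its proof follows the energy method used by Meyer \cite{Me}, together with an idea of Yan and Yao \cite{YY} for the stability of the Riesz inequality.

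\begin{Lemma}\label{patch}
Consider the solution of (\ref{Euler}) with vorticity $2\pi\sum\kappa_j\mu_j(t)$, where $\sum\kappa_j=0$ and each $\mu_j(0)$ is the uniform probability measure on a disc of radius $\delta$. Let $z_j(t)$ be the barycenter of the transported measure $\mu_j(t)$. If $z(t)$ is moderate on $[0,T']\subset[0,T]$, then, on that interval, $\dot z-b(z)$ is negligible and $\mu_j$ is supported within $r=\delta^{1/4}$ of $z_j$.
\end{Lemma}

\subsection*{Proof of Lemma \ref{patch}}
We work on the maximal interval on which the support condition holds.

\subsubsection*{Step 1}
Let $A$ be the patch carrying $\mu=\mu_j(t)$. Let $G(s)=\mu\otimes\mu(|x-x'|>s)$, and let $G_0$ be the same function for a disc. By the Riesz rearrangement inequality, $G\ge G_0$. Thus
$$
D_j=\iint\log|x-x'|\,d\mu_j\,d\mu_j\Big|_0^t=\int_0^\infty(G-G_0)\frac{ds}s\ge0 .
$$
Assume that $D_j$ is small. Since $G_0=0$ beyond $2\delta$, we get $G(4\delta)\le2D_j$. So there is a subset $A'\subset A$, of diameter at most $8\delta$, with $\mu(A')\ge1-2D_j$. Also
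$$
\iint_{A'\times A'}|x-x'|^2d\mu\,d\mu\le\int_0^{8\delta}2sG\,ds\le\delta^2(1+128D_j).
$$
Let $a$ be the barycenter of $A'$, and let $A_0$ be the disc of center $a$ and radius $\delta$. The last inequality gives
$$
\int_{A'\triangle A_0}\big||x-a|^2-\delta^2\big|\,dx\le C\delta^4D_j,
$$
whence $|A'\triangle A_0|\le C\delta^2\sqrt{D_j}$. Moreover $|z_j-a|\le CrD_j$. Let $\varphi$ be harmonic near the patch, with second derivatives $O(1)$. Subtracting its affine part at $a$ and using the mean value property on $A_0$, we find
\begin{equation}\label{mean}
\int\varphi\,d\mu-\varphi(z_j)=O(\delta^2\sqrt{D_j}+r^2D_j).
\end{equation}
In any case, the left-hand side is $O(r^2)$.

\subsubsection*{Step 2}
Let $D$ be the supremum of the $D_j$ over $j$ and time. Let $\mathcal E$ denote either $r^2$ or, if $D$ is small, $\delta^2\sqrt D+r^2D$. A patch does not move its own barycenter, so $\dot z=b(z)+O(\mathcal E)$. Hence $H(z)$ varies by $O(\mathcal E)$. The interaction energy of distinct patches is $H(z)+O(\mathcal E)$. Conservation of energy now gives $\sum\kappa_j^2D_j=O(\mathcal E)$. The first choice of $\mathcal E$ shows that $D$ is small. The second then shows that $D=O(\delta^4)$.

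\subsubsection*{Final step}
Let a particle be at $z_j+x$, with $r/2\le|x|\le r$. The part $A'$ induces on it the velocity $i\kappa_j/\bar x+O(\delta/r^2)$. The part $A\setminus A'$ has density $O(\delta^{-2})$ and mass $O(D)$, so it induces $O(\sqrt D/\delta)=O(\delta)$. Therefore
$$
\dot x=\frac{i\kappa_j}{\bar x}-i\bar\sigma_j\bar x+O(r^2).
$$
Since $\dot\sigma_j=O(1)$, it follows that
$$
\frac d{dt}\Big(\log|x|-\re\frac{\sigma_jx^2}{2\kappa_j}\Big)=O(r).
$$
So no particle can cross this annulus before time $T$, and the support condition persists. \qed

\medskip
The remaining errors are negligible, but they could still grow exponentially. We now prevent this.

\begin{Proposition}\label{P4}
Let $y$ be an almost exact motion with $\sum\kappa_j=0$. There are smooth solutions $U$ such that, uniformly in time,
$$
\Big\|\curl U-2\pi\sum\kappa_j\delta_{y_j}\Big\|_*=o(1),\qquad\|\curl U\|_1\le2\pi\sum|\kappa_j|+o(1),
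$$
$$
\|U\|_2^2=H(y(0))+2\pi\big(\log^2\lambda+\tfrac14\big)\sum\kappa_j^2+o(1).
$$
\end{Proposition}

\subsection*{Proof of Proposition \ref{P4}}
\subsubsection*{Step 1}
Let $\Lambda_0$ be a moderate Lipschitz constant of $b$ near the motion, for the maximum norm. Divide $[0,T]$ into cycles of length $\tau$, with $1/\tau$ moderate and $\Lambda_0\tau=o(1)$. Let $\Lambda$ bound the motion and $1/\tau$. With $K$ large, set
$$
\beta=\Lambda^{-K},\qquad c=\beta^{-K},\qquad\gamma=c^{-K}.
$$
We write $O_\beta$ when fixed powers of $1/\beta$ are also allowed.

Divide each cycle into $4n$ equal slots. Each slot $l$ is assigned a \emph{target} $j$ and a vector $n_l\in\{\pm1,\pm i\}$, every combination occurring once per cycle. Let $t_l$ be the midpoint of the slot.

Choose a unit vector $e_l$ within $1/100$ of $1$ if $n_l=\pm1$, and of $i$ otherwise. By the pigeonhole principle, we can arrange that the line $y_j(t_l)+\rit e_l$ passes at distance $\gtrsim1$ from the other $y_k(t_l)$. Choose $s_l=\pm1$ so that
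$$
\tilde n_l=-s_l\operatorname{sign}(\kappa_j)e_l
$$
is within $1/100$ of $n_l$, and set
$$
Y_l(t)=y_j(t_l)+\big(is_l\beta+c(t-t_l)\big)e_l .
$$
The distance from $Y_l(t)$ to $y_j(t)$ is at least $(\beta+c|t-t_l|)/2$. Its distance to the other $y_k(t)$ is $\gtrsim1+c|t-t_l|$. Two different $Y_l$ stay at distance $\gtrsim c$, because the $t_l$ are distinct and the $e_l$ lie in a sector of angle less than $2\pi/3$.

Given parameters $\theta_l\in[1,2]$, we add for each slot a dipole $Z_l\pm w_l/2$, with strengths $\pm g_l$ and $P_l=-ig_l/\bar w_l$, where
$$
g_l^2=\frac{\theta_l\,\gamma\,c^3\beta^2}{\pi|\kappa_j|},\qquad Z_l(0)=Y_l(0),\qquad P_l(0)=ce_l .
$$
There are $O(1)$ such dipoles. We replace their vortices, and the $y_j(0)$, by discs of radius $\delta$, and solve the Euler equations. From now on, $z_j$ and $Z_l\pm w_l/2$ denote the barycenters of the patches.

These barycenters are defined for all times and depend continuously on $\theta$. By Brouwer's theorem, we can choose $\theta$ so that
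\begin{equation}\label{feedback}
\theta_l=1+\min\Big\{1,\;\frac{\big(n_l\cdot(y_j-z_j)(t_0)\big)_+}\gamma\Big\}\qquad\text{for all }l,
\end{equation}
where $t_0$ is the beginning of the cycle containing the slot $l$. We argue on the maximal interval on which
\begin{equation}\label{boot}
|z_j-y_j|\le\gamma^{1/2},\qquad|Z_l-Y_l|\le c^{-1/2},\qquad|P_l-ce_l|\le c^{1/2}.
\end{equation}
There the whole configuration is moderate, and Lemma \ref{patch} applies.

\subsubsection*{Step 2}
Consider one dipole. Drop its index and rotate the plane so that $e_l=1$. Let $F(t,x)=\sum i\kappa_k/\ov{(x-z_k)}$, evaluated at $x=Z$. The length of the dipole and the fields of the other dipoles are bounded by $\gamma^{1/2}$ times a fixed power of $c$. Hence, up to errors $O(c^{-10})$,
$$
\dot Z=P+F,\qquad\dot{\bar P}=\frac{\bar P^2}P\,\partial_{\bar x}F .
$$
With $d=1+c|t-t_l|$, we have $F=O_\beta(1/d)$, while $\partial_{\bar x}F$ and $\partial_tF$ are $O_\beta(d^{-2})$. A first integration gives $P=c+O_\beta(1)$. It follows that $\frac d{dt}(\bar P-F)=O_\beta(d^{-2})$, and so
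\begin{equation}\label{ray}
P=c+\bar F+O_\beta(1/c),\qquad\dot Z=c+F+\bar F+O_\beta(1/c).
\end{equation}
In particular $|Z-Y_l|=O_\beta(c^{-1}\log c)$. The last two bounds in (\ref{boot}) are thus improved.

Let $\zeta=Z-z_k$. Up to a relative error $O(c^{-10})$, the dipole induces at $z_k$ the velocity $g^2/(P\bar\zeta^2)$. By (\ref{ray}), we have $c^2/P=\dot{\bar\zeta}-F-2\bar F+O(1)$. So this velocity is
\begin{equation}\label{kick}
-\frac d{dt}\Big(\frac{g^2}{c^2\bar\zeta}\Big)-\frac{g^2}{c^2}\,\frac{F+2\bar F+O(1)}{\bar\zeta^2},\qquad\text{with}\quad\frac{g^2}{c^2}=O(\gamma c\beta^2).
\end{equation}
The quantity $g^2/(c^2\bar\zeta)$ is always $O(\gamma c)$. It is $O(\gamma\beta^2)$ at the endpoints of cycles, and its norm in $L^1(0,T)$ is $O(\gamma\beta^2\log c)$.

On a given cycle, the second term of (\ref{kick}) has $L^1$ norm $O(\gamma\beta)$, unless the slot belongs to that cycle and $k$ is its target $j$. In that case, $F=i\kappa_j/\bar\zeta+O(1)$, and $\zeta=c(t-t_l)+is_l\beta$ up to a relative error $O_\beta(c^{-1/2})$. The $L^1$ norm is then at most $C\gamma$. By residues,
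$$
\int_\rit\frac{dx}{(x\mp i\beta)^3}=0,\qquad\int_\rit\frac{dx}{(x\pm i\beta)(x\mp i\beta)^2}=\pm\frac{i\pi}{2\beta^2}.
$$
So, in the original frame, the integral of the second term over the cycle is
$$
-s_l\frac{\pi\kappa_jg_l^2}{c^3\beta^2}\,e_l+O(\gamma\beta)=\theta_l\gamma\,\tilde n_l+O(\gamma\beta).
$$

\subsubsection*{Final step}
Assume that $\max|z_j-y_j|\le\gamma$ at the beginning $t_0$ of a cycle, as is true for $t_0=0$. By Step 2 and $\Lambda_0\tau=o(1)$, on this cycle,
$$
\int\max_j|z_j-y_j|\,dt\le C\gamma\tau,\qquad\max_j|z_j-y_j|=O(\gamma c).
$$
This improves the first bound in (\ref{boot}). Summing over the four slots with target $j$, we also get
$$
(z_j-y_j)(t_0+\tau)=(z_j-y_j)(t_0)+\gamma\sum\theta_l\tilde n_l+o(\gamma).
$$
By (\ref{feedback}), $\gamma\sum\theta_ln_l=(y_j-z_j)(t_0)$. So the new error is at most $8\gamma/100+o(\gamma)\le\gamma$. By induction, (\ref{boot}) holds on $[0,T]$.

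The added dipoles contribute $o(1)$ to the vorticity mass and to the energy. We compute the energy at $t=0$, where the patches are discs. Thus the patch solution has the three required properties. A fine enough mollification of its initial vorticity gives $U$. \qed

\section{The relaxation of the IVP}\label{s5}
Let $(V,R)$ be of type $(E,m)$. We apply Propositions \ref{P1}, \ref{P2}, \ref{P3} and \ref{P4} in turn. The motion of Proposition \ref{P3} has $\sum\kappa_j^2\le C\lambda^{-1/2}$, so the self-energy of the patches is $o(1)$. We get smooth solutions with
$$
\|U\|_2^2=E+\epsilon+o(1),\qquad\|\curl U\|_1\le m+2\epsilon+o(1),
$$
and $\|\curl(U-V)\|_*\le\epsilon+o(1)$. Letting $\lambda\to\infty$ and then $\epsilon\to0$ proves the following result.

\begin{Theorem}\label{approx}
Let $(V,R)$ be a solution of (\ref{ER}) of type $(E,m)$. There are smooth solutions $U_n$ of the Euler equations such that
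$$
\|U_n\|_2^2\to E,\qquad\limsup\|\curl U_n\|_1\le m,\qquad\sup_t\|\curl(U_n-V)\|_*\to0 .
$$
In particular, $U_n\to V$ in $C_wL^2$ and in $C([0,T];L^p_{loc})$ for all $p<2$.
\end{Theorem}

\begin{Corollary}\label{closure}
Let $V:[0,T]\to L^2$ be weakly continuous, with $\curl V(0)$ compactly supported. The following are equivalent.

(i) $V$ is the limit in $C_wL^2$ of smooth solutions with bounded energy and bounded vorticity mass.

(ii) $V$ solves (\ref{sub}) for some $M$, and $M(t)$ and $\curl V(t)$ are measures with uniformly bounded masses.
\end{Corollary}

\subsection*{Proof of Corollary \ref{closure}}
If (i) holds, take for $M$ a weak limit of $U_n\otimes U_n$. Assume (ii). Mollify $V$ and $M$ in space, obtaining $\tilde V$ and $\tilde M$. Let $M'$ be a much finer mollification in time of $\tilde M$, extended by zero, and let $v=\tilde V(0)-\PP\nabla\cdot\int_0^tM'$. Then $v-\tilde V$ is small in $L^2$ and its curl is small in $L^1$, uniformly in time. So $(v,M'-v\otimes v)$ is of type $(E,m)$, with constants independent of the mollifications. Theorem \ref{approx} and a diagonal argument give (i). \qed

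\begin{rem}
Cancellation already fails near a circular vortex sheet. Let $u_0=ix$ in the unit disc and $u_0=0$ outside. We use a circular version of the mixing layer of \cite{Sz}:
$$
V=ix\,\Theta\Big(\frac{|x|^4-1}{ct}\Big),\qquad R=\frac{(c^2t^2-(|x|^4-1)^2)_+}{8ct^2|x|^4}\;x\odot ix,
$$
where $\Theta(s)=\min(1,(1-s)_+/2)$. This pair solves (\ref{ER}), with $\|V(t)\|_2^2=\frac\pi2(1-ct/3)$ and $\|R(t)\|_1\le Cc^2t$. For small $c$, it is of type $(\|u_0\|_2^2,\,\|\curl u_0\|_1+Cc)$. Hence $U_n(0)\to u_0$ strongly in $L^2$. But $V$ is not a weak solution, since circular weak solutions are steady. The singular part of $\curl u_0$ has a sign here. So the conclusion of Delort's theorem does not withstand an arbitrarily small excess of vorticity mass in the approximating data.
\end{rem}

\section{A ``no cancellation'' result for a fixed datum}\label{s6}
\begin{Theorem}\label{main}
Let $V\in C([0,T];L^2(\rit^2))$ be divergence-free and let $\epsilon>0$. There are a vortex sheet datum $u_0$ and sequences $\ell_k\to0$, $\nu_k\to0$ with the following property. The Euler solutions $u^{\ell_k}$ with data $\rho_{\ell_k}*u_0$, and the Navier-Stokes solutions $u_{\nu_k}$ with datum $u_0$, converge in $C_wL^2$ and in $C([0,T];L^p_{loc})$, $p<2$, to the same field $u^*$, and
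$$
\|u^*(t)-V(t)\|_2\le\epsilon\qquad\text{for }\epsilon\le t\le T .
$$
In particular, there is a vortex sheet datum for which this limit is not a weak solution of the Euler equations.
\end{Theorem}

N.B. The datum depends neither on the smoothing length nor on the viscosity, and there is no external force.

\subsection*{Proof of Theorem \ref{main}}
The fields $\nabla^\perp\Delta\phi$, with $\phi\in C^\infty_c([0,T]\times\rit^2)$, are dense among the divergence-free fields of $C([0,T];L^2)$. So we may assume that $V$ has this form. It then solves (\ref{ER}) with $R=-\mathcal L\partial_t\phi-V\otimes V$.

Given $E$ and $m$, call a pair \emph{strict} if it is of type $(E_1,m_1)$ for some $E_1<E$ and $m_1<m$, and if its vorticity belongs to $C([0,T];L^1)$. We fix $E$ and $m$ so that our pair is strict. On bounded sets, convergence in $C_wL^2$ is given by
$$
\dist(u,v)=\sup_t\sum_j2^{-j}\Big|\int(u-v)(t)\cdot\varphi_j\Big|,
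$$
where $(\varphi_j)$ is dense in the unit ball of $L^2$.

The point is that the datum of an approximating solution is itself the starting point of a strict pair. More precisely, Steps 1 and 2 prove the following claim.

\emph{If $(V,R)$ is strict and $\eta>0$, there are a smooth solution $U$ and a strict pair $(V',R')$ with $V'(0)=U(0)$ and}
\begin{equation}\label{restart}
\begin{gathered}
\dist(U,V)+\dist(V',V)+\|V'(0)-V(0)\|_{H^{-2}}\le\eta,\\
\sup_{t\ge\eta}\|V'(t)-V(t)\|_2\le\eta .
\end{gathered}
\end{equation}
Below, ``small'' means as small as we wish, the parameters being chosen in the order in which they are introduced. We fix a smooth $\theta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsubsection*{Step 1}
We first make the stress small near $t=0$, and put all the available energy in the datum. Take a symmetric $R_0\in C_c^\infty$ close to $R(0)$ in $L^1$, a small time $t_1$, a reservoir $B$ with small vorticity mass, and a small $r$. Set $V_1=V_0+b$, where
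$$
V_0=V+\Big(\int_0^t\theta(s/t_1)ds\Big)\PP\nabla\cdot R_0,\qquad b=\big(E_1-\|V(0)\|_2^2\big)^{1/2}\theta(2t/t_1)B^r .
$$
Write $\partial_tb=\nabla\cdot N$, with $N$ symmetric and small in $L^1$. Since $\nabla\cdot(b\otimes b)$ is a gradient, $V_1$ solves (\ref{ER}) with
$$
R_1=R-\theta(t/t_1)R_0+V\otimes V-V_0\otimes V_0-2V_0\odot b-N .
$$
The product $V_0\odot b$ is small in $L^1$, because $b$ has small support. So, up to small errors,
$$
\|R_1(t)\|_1\le(1-\theta(t/t_1))\|R(t)\|_1,\qquad\|V_1(0)\|_2^2=E_1 .
$$
As $b=0$ for $t\ge t_1$, the pair $(V_1,R_1)$ is of type $(E_1,m_1)$ up to small errors.

Let $U_n$ be given by Theorem \ref{approx} for this pair, and let $d_n=U_n(0)-V_1(0)$. Then $\|\curl d_n\|_*\to0$. Since $d_n\rightharpoonup0$ and the energies nearly agree, $\limsup\|d_n\|_2$ is small.

\subsubsection*{Step 2}
We cannot simply add $d_n$ to $V_1$, because its vorticity mass is not small. We therefore remove its fine scales in a short time.

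Let $G$ be the fundamental solution $|x|^2\log|x|/(8\pi)$ of $\Delta^2$, multiplied by a cutoff equal to $1$ near the origin. Then $\Delta^2G=\delta_0-\psi$ with $\psi\in C_c^\infty$. With $G_\sigma=\sigma^2G(\cdot/\sigma)$ and $\psi_\sigma=\sigma^{-2}\psi(\cdot/\sigma)$, we get
$$
d_n-\psi_\sigma*d_n=\nabla\cdot N_n,\qquad N_n=\mathcal L(G_\sigma*\curl d_n),\qquad\|N_n\|_1\le Cm\sigma^2 .
$$
Choose $t_2\le t_1/2$ so that $\curl V_1$ has small oscillation in $L^1$ on $[0,2t_2]$. Then choose $\sigma$ so that $\sigma^2/t_2$ is small. Finally choose $n$ so large that $\|d_n\|_2$, $\dist(U_n,V_1)$ and
$$
\|\psi_\sigma*\curl d_n\|_1\le C_\sigma\|\curl d_n\|_*
$$
are small. Set $U=U_n$ and
$$
V'=V_1+\theta(t/t_2)\,d_n+(1-\theta(t/t_2))\,\psi_\sigma*d_n,
$$
$$
R'=R_1+V_1\otimes V_1-V'\otimes V'-t_2^{-1}\theta'(t/t_2)N_n .
$$
This pair solves (\ref{ER}), and $V'(0)=U(0)$. Uniformly in time, $V'-V_1$ is small in $L^2$ and $R'-R_1$ is small in $L^1$.

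For $t\ge2t_2$, $\curl(V'-V_1)$ is small in $L^1$. For $t\le2t_2$, $R'$ is small and, up to a small error in $L^1$, $\curl V'$ is a convex combination of $\curl V_1(0)$ and $\curl U(0)$. Thus $(V',R')$ is of type $(E_1,m_1)$ up to small errors, and so it is strict. Since $B^r$ tends to $0$ weakly in $L^2$ and strongly in $H^{-2}$, (\ref{restart}) holds. This proves the claim.

\subsubsection*{Final step}
Starting from $V^0=V$, we apply the claim repeatedly, with numbers $\eta_k\le2^{-k}\epsilon$ chosen as we go. This gives smooth solutions $U^k$ and strict pairs $(V^k,R^k)$, $k\ge1$, with $V^k(0)=U^k(0)$.

Once $U^k$ is known, choose $\ell_k,\nu_k\le1/k$ so that, for the datum $u_0=U^k(0)$,
\begin{equation}\label{open}
\dist(u^{\ell_k},U^k)+\dist(u_{\nu_k},U^k)<1/k .
\end{equation}
This is possible by the usual $L^2$ stability estimate around the smooth solution $U^k$.

There is then $\eta_k'>0$ such that (\ref{open}) holds for every vortex sheet datum with $\|u_0\|_2^2\le E$ and $\|u_0-U^k(0)\|_{H^{-2}}\le\eta_k'$. For $u^{\ell_k}$, this is because convolution with $\rho_{\ell_k}$ maps $H^{-2}$ continuously into $L^2$. For $u_{\nu_k}$, it is because, at fixed viscosity, weak $L^2$ convergence of the data implies convergence of the planar Leray solutions in $C_wL^2$, by compactness and uniqueness. We require that $\sum_{j>k}\eta_j\le\eta_k'$.

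By (\ref{restart}), $U^k(0)$ converges in $H^{-2}$ to some $u_0$. By lower semicontinuity, $\|u_0\|_2^2\le E$ and $\|\curl u_0\|_1\le m$. So $u_0$ is a vortex sheet datum, and it satisfies (\ref{open}) for every $k$.

By (\ref{restart}) again, $V^k$ and $U^k$ converge in $C_wL^2$ to a common limit $u^*$, and $\|u^*(t)-V(t)\|_2\le\epsilon$ for $t\ge\epsilon$. By (\ref{open}), $u^{\ell_k}$ and $u_{\nu_k}$ converge to $u^*$ too. The convergence in $L^p_{loc}$ follows from (\ref{bounds}).

Finally, choose a field $V$ that is not a weak solution, such as $V=tB$. The weak formulation of (\ref{Euler}) then fails for some divergence-free test field supported in $\{t>0\}$. If $\epsilon$ is small enough, it fails for $u^*$ with the same test field. This completes the proof of Theorem \ref{main}. \qed

\end{document}
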